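# Massless objects, instantons, and iterated logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haiden, Katzarkov, Kontsevich and Pandit determined the gradient flow on the metrics of a semistable quiver representation up to a bounded factor, for positive masses. We show that this factor converges, and we allow masses to vanish. Using massless vertices to model instantons, we then find the exact asymptotics of Donaldson's heat flow on any holomorphic bundle over a compact Kähler surface, away from the bubbling points. The exponents can differ from those given by the lattice of saturated subsheaves. This disproves the expected form of the theory in every dimension at least two.

## 1. Introduction

The paper has a finite-dimensional and an infinite-dimensional half. The first strengthens the main theorem of [HKKP1] on quiver representations. The second applies the stronger theorem to vector bundles whose flow develops singularities at infinite time.

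### 1.1 Background

Let $E=(E_i,\phi_\alpha)$ be a complex representation of a quiver, and let $\theta_i\in\mathbb R$. Put $\theta(F)=\sum\theta_i\dim F_i$. Then $E$ is *semistable* if $\theta(E)=0$ and $\theta(F)\le0$ for all subrepresentations $F$. Given Hermitian metrics on the $E_i$, write
$$[\phi^*,\psi]=\sum_\alpha(\phi_\alpha^*\psi_\alpha-\psi_\alpha\phi_\alpha^*),\qquad \mu(\phi)=[\phi^*,\phi].$$
Semistable representations form an abelian category of finite length. By King's theorem [K], its simple objects admit *harmonic* metrics, meaning that $\mu(\phi)=\theta$. For masses $m_i$, the associated flow on metrics is
$$e(h):=m\,h^{-1}\dot h-[h^{-1}\phi^*h,\phi]+\theta=0.\tag{1.1}$$
For $m_i>0$, the paper [HKKP1] constructs the *iterated weight filtration* $E_{\le\lambda}$, indexed lexicographically by $\lambda\in\mathbb R^n$. It proves that on the step labeled $\lambda$ the metric grows, up to a bounded factor, like
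$$L_\lambda(t)=t^{\lambda_1}(\log t)^{\lambda_2}\cdots(\log^{(n-1)}t)^{\lambda_n}.$$

For a holomorphic bundle $E$ on a compact connected Kähler manifold $(X,\omega)$, the analogous flow is
$$e(h):=h^{-1}\dot h+K_h=0,\qquad K_h=i\Lambda_\omega F_h.\tag{1.2}$$
It exists for all time [D2]. The usual normalization differs by a scalar factor and a rescaling of time.

The asymptotics of (1.2) on curves were found in [HKKP2]. Ibáñez Núñez [I] generalized the filtration to moduli stacks and conjectured a version of the theorem for reductive groups. Lam [L] proved that conjecture, and also treated (1.2) for semistable bundles whose Jordan–Hölder graded sheaf is locally free. These results all hold up to bounded factors.

When the graded sheaf is singular, curvature concentrates. On surfaces the limiting connection and the bubbling points were identified by Daskalopoulos and Wentworth [DW1, DW2]. Examples of bubbling at infinite time on $\mathbb R^4$ are constructed in [SWZ]. An extension of the asymptotics to the singular case, valid outside codimension two, is anticipated in the introduction of [HKKP2]. Lam [L, after Theorem 1.1] expects it to be governed by the lattice of subobjects in coherent sheaves modulo codimension two.

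### 1.2 Asymptotics of the gradient flow

We allow arbitrary $m_i\ge0$, and call a vertex *massive* if $m_i>0$. Iterated weight filtrations still exist (Theorem 3.2), although they need not be unique.

At a massless vertex (1.1) is a constraint, which may have no solution. We therefore work with *almost solutions*: $C^1$ paths of metrics with $\int^\infty|e(h)|_h\,dt<\infty$. Every solution is an almost solution.

**Theorem A.** *Let $E$ be semistable, let $m_i\ge0$, and fix any iterated weight filtration. Almost solutions of (1.1) exist. For each almost solution $h$ there is a harmonic metric $h_\infty$ on $\bigoplus_\lambda\mathrm{gr}_\lambda E$, with orthogonal summands, such that at every massive vertex*
$$\lim_{t\to\infty}\frac{h(t)(v,v')}{\sqrt{L_\lambda(t)L_{\lambda'}(t)}}=h_\infty([v],[v'])\qquad(v\in E_{\le\lambda},\ v'\in E_{\le\lambda'}).\tag{1.3}$$

For positive masses this replaces the term $O(1)$ in the main theorem of [HKKP1] by a constant plus $o(1)$. It also shows that the filtration is independent of all choices at the massive vertices.

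### 1.3 Kähler surfaces

For a sheaf $F$ of positive rank put $\lambda_0(F)=-2\pi\deg F/(\mathrm{rk}F\cdot\mathrm{Vol}X)$. The degree is normalized so that the Hermitian–Einstein metric of a stable bundle [D2, UY] has $K=-\lambda_0$.

Let $X$ be a surface. Tilting $\mathrm{Coh}X$ at the zero-dimensional sheaves gives an abelian category $\mathcal P\subset D^b_{\rm coh}(X)$ which contains the torsion-free sheaves and the shifted skyscrapers $\mathcal O_p[-1]$. Let $\mathcal A_{\lambda_0}\subset\mathcal P$ be the extension closure of the $\mathcal O_p[-1]$ and the stable bundles with the given $\lambda_0$.

These generators have only scalar endomorphisms, and there are no nonzero maps between distinct ones. By Ringel's theorem [R, §1.2], the extension closure of such a collection is abelian of finite length, with the generators as its simple objects. On projective surfaces this category is familiar from the relation between Bridgeland stability and the Uhlenbeck compactification [LQ, T].

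A stable torsion-free sheaf $F$ is an extension in $\mathcal P$ of $F^{**}$ by $(F^{**}/F)[-1]$. Hence the Harder–Narasimhan quotients of a bundle $E$ form an object of a finite product of categories $\mathcal A_{\lambda_0}$. Give each object the mass $\mathrm{Vol}X\cdot\mathrm{rk}$, so that **points are massless**, and choose an iterated weight filtration.

This refines the Harder–Narasimhan filtration to a filtration of $E$ in $\mathcal P$, with labels $\lambda=(\lambda_0,\lambda_1,\dots,\lambda_n)$ and
$$\mathrm{gr}_\lambda E=W_\lambda\oplus\bigoplus_{p\in Z}V_{p,\lambda}\otimes\mathcal O_p[-1].$$
Here $W_\lambda$ is a polystable bundle and $Z$ is the finite set of points that occur. Over $X^\circ=X\setminus Z$ we have a filtration by subbundles. We include a factor $e^{\lambda_0t}$ in $L_\lambda$.

In any dimension, if the Harder–Narasimhan quotients are successive extensions of stable bundles of equal slope, we make the same definitions inside $\mathrm{Coh}X$, without points.

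**Theorem B.** *Let $E$ be any holomorphic bundle on a compact Kähler surface, or a bundle with locally free Harder–Narasimhan–Seshadri graded sheaf on any compact Kähler manifold. For every solution $h$ of (1.2) there is an orthogonal sum $h_\infty$ of Hermitian–Einstein metrics on the $W_\lambda$ such that (1.3) holds locally uniformly over $X^\circ$.*

**Corollary C.** *For each $l\ge1$ there is a semistable rank two bundle on $\mathbb P^2$, with a section $\sigma$ vanishing at one point, such that for every solution of (1.2), away from that point,*
$$|\sigma|^2_{h(t)}\sim\mathrm{const}\cdot t^{-(l+1)/2}.$$
*The lattice of saturated subsheaves of degree zero predicts $t^{-1/2}$ for every $l$. That prediction also fails in every higher dimension.*

In dimension at least three we do not determine the asymptotics for general singular graded sheaves.

### 1.4 Outline

Section 2 treats the example in Corollary C. Section 3 constructs the filtrations, and Section 4 proves Theorem A. The change of time scale and the Green's operator correction used there come from [HKKP1]. We replace the monotonicity argument of that paper by an $L^1$ inequality, which tolerates errors at massless vertices and inside instantons. Section 5 proves estimates for instantons that are uniform as they degenerate. Section 6 proves Theorem B.

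## 2. Example on the projective plane

### 2.1 Weight filtration

Let $\Gamma=\{z_1^l=z_2=0\}\subset\mathbb C^2\subset\mathbb P^2$, supported at $p$. Since $H^2(\mathcal O)=0$, the Serre construction gives a vector bundle
$$0\to\mathcal O\xrightarrow{\sigma}E\to\mathcal I_\Gamma\to0.$$
A rank one subsheaf that maps nontrivially to $\mathcal I_\Gamma$ and is saturated in $E$ has the form $\mathcal O(-C)$, for a nonzero effective divisor $C$. So the lattice of saturated subsheaves of degree zero is $0\subset\mathcal O\subset E$, and its weights are $-\frac12,\frac12$.

In $\mathcal A_0$, however, $\mathcal I_\Gamma$ is an extension of $\mathcal O$ by $\mathcal O_\Gamma[-1]$. Thus $E$ has a composition series with factors
$$\mathcal O,\ \underbrace{\mathcal O_p[-1],\dots,\mathcal O_p[-1]}_{l},\ \mathcal O.$$
No extension of two consecutive factors splits. For the first, this holds because $\mathrm{Ext}^1(\mathcal O_p,E)=0$. The middle ones are subquotients of the uniserial sheaf $\mathcal O_\Gamma$, and the last is the sheaf $\mathcal I_p$.

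Label the factors from $-\frac{l+1}2$ to $\frac{l+1}2$ in steps of one. The derived representation (Section 3.1) is a chain $\mathbb C\leftarrow\cdots\leftarrow\mathbb C$ of isomorphisms. Its parameter $\theta'$ is negative at the sink, opposite at the source, and zero elsewhere. It is therefore stable, and we have an iterated weight filtration of depth one.

### 2.2 Asymptotics

Theorem B now gives the formula in Corollary C. Solutions pull back to solutions on any Kähler product $\mathbb P^2\times X'$, and the computation of the lattice there is the same. This proves the corollary.

For $l=1$ the mechanism is visible in (1.1), with masses $1,0,1$ and $x=\log h$:
$$\dot x_-=-e^{x_--x_0},\qquad 0=e^{x_--x_0}-e^{x_0-x_+},\qquad\dot x_+=e^{x_0-x_+}.$$
A solution is $x_0=0$, $x_\pm=\pm\log t$. The massless vertex doubles the gap between the massive ones. On the surface, its equation becomes the real ADHM equation.

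## 3. Weight filtrations with massless objects

Let $\mathcal A$ be a $\mathbb C$-linear abelian category of finite length, with finite-dimensional $\mathrm{Hom}$ and $\mathrm{Ext}^1$. Let $m:K_0(\mathcal A)\to\mathbb R$ be a homomorphism which is nonnegative on objects.

### 3.1 The derived representation

As in [HKKP1], an increasing $\mathbb R$-filtration of $E$ is *paracomplemented* if $E_{\le\lambda'}/E_{<\lambda}$ is semisimple whenever $0\le\lambda'-\lambda<1$.

For such a filtration $E_{\le\lambda}/E_{\le\lambda-1}$ is semisimple. So the class of $E_{\le\lambda}$ in $\mathrm{Ext}^1(\mathrm{gr}_\lambda,E_{<\lambda})$ lifts to
$$\tilde\epsilon_\lambda\in\mathrm{Ext}^1(\mathrm{gr}_\lambda,E_{\le\lambda-1}).\tag{3.1}$$
Its image $\epsilon_\lambda\in\mathrm{Ext}^1(\mathrm{gr}_\lambda,\mathrm{gr}_{\lambda-1})$ does not depend on the lift, because $\mathrm{gr}_{\lambda-1}$ is a summand of $E_{<\lambda}/E_{<\lambda-1}$.

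Write $\mathrm{gr}_\lambda=\bigoplus_SS\otimes V_{S,\lambda}$ with $S$ simple. Then $\epsilon=(\epsilon_\lambda)$ makes the $V_{S,\lambda}$ into a quiver representation $E'$, the *derived representation*. The arrows $(S,\lambda)\to(S',\lambda-1)$ are indexed by a basis of $\mathrm{Ext}^1(S,S')$. Put
$$m'_{S,\lambda}=m(S),\qquad\theta'_{S,\lambda}=\lambda\,m(S).$$

Subspaces of the $V_{S,\lambda}$ correspond to objects $E_{<\lambda}\subset F_\lambda\subset E_{\le\lambda}$. They form a subrepresentation exactly when all $F_\lambda/F_{\lambda-1}$ are semisimple. Indeed, both conditions say that $\epsilon_\lambda$ vanishes in $\mathrm{Ext}^1(F_\lambda/E_{<\lambda},E_{\le\lambda-1}/F_{\lambda-1})$.

**Definition 3.1.** A *weight filtration* is a paracomplemented filtration for which $E'$ is $\theta'$-semistable. An *iterated weight filtration of depth $0$* is the trivial filtration of a semisimple object. One of depth $n$ consists of a weight filtration together with an iterated weight filtration of depth $n-1$ of $E'$, in the category of $\theta'$-semistable representations with masses $m'$.

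The filtration of $E'$ filters each $\mathrm{gr}_\lambda$, so we obtain an $\mathbb R^n$-filtration of $E$. By the description of the subrepresentations above, for positive $m$ this is the filtration of [HKKP1].

### 3.2 Existence

We minimize a norm, as is done for graphs in [HKKP1] and for stacks in [I].

**Theorem 3.2.** *Every object has an iterated weight filtration.*

*Proof.* A paracomplemented filtration arises from a composition series $0=F_0\subset\dots\subset F_N=E$ and labels $\lambda_1\le\dots\le\lambda_N$ satisfying
$$\lambda_l-\lambda_k\ge1\quad\text{whenever }F_l/F_{k-1}\text{ is not semisimple.}$$
Conversely, all such data give a paracomplemented filtration. Only finitely many nonempty polyhedra and mass vectors occur in this way.

The energy $\sum\lambda_k^2\,m(F_k/F_{k-1})$ attains its minimum on each polyhedron, since the projection to the massive coordinates is a closed polyhedron. Choose a filtration of least energy. Translating all labels shows that $\theta'(E')=0$.

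Given a subrepresentation $F=(F_\lambda)$, lower the label of each $F_\lambda/E_{<\lambda}$ by a small $\eta>0$. The only new intervals of length less than one correspond to the semisimple objects $F_\lambda/F_{\lambda-1}$, so the filtration remains paracomplemented. The energy changes by $-2\eta\,\theta'(F)+O(\eta^2)$. Hence $\theta'(F)\le0$, and we have a weight filtration.

We have $\dim E'=N$. If $E'$ has length less than $N$ in the semistable category, we finish by induction on $N$. Otherwise its composition factors are one-dimensional, so $\theta'$ vanishes on its support. Doubling all labels then gives a weight filtration with $\epsilon=0$ and $\theta'=0$, whose derived representation is semisimple. ∎

## 4. Gradient flow on quiver representations

Put $\mathcal B=\prod\mathrm{End}(E_i)$. For a path $g$ of invertible elements write $\phi^g=g\phi g^{-1}$ and $w(g)=\dot gg^{-1}+(\dot gg^{-1})^*$. Then
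$$g\,e(g^*g)\,g^{-1}=m\,w(g)-\mu(\phi^g)+\theta.$$

### 4.1 Comparison of almost solutions

We use the elementary inequality
$$(1-e^{y-x})(\tanh x-\tanh y)\ge\tfrac14(\tanh x-\tanh y)^2.\tag{4.1}$$
To check it, note that the two factors on the left have the same sign, and that $|1-e^{y-x}|\ge\frac14\min(|x-y|,2)$.

**Lemma 4.1.** *Let $k$ and $h=ke^s$ be almost solutions, and let $u=\tanh s$. Then $\mathrm{tr}(m\log\cosh s)$ has a finite limit as $t\to\infty$, and $|[\phi,u]|_k^2$ is integrable.*

*Proof.* The derivative of $\mathrm{tr}(m\log\cosh s)$ is $\mathrm{tr}(mu(h^{-1}\dot h-k^{-1}\dot k))$. In a $k$-orthonormal eigenbasis of $s$ it equals
$$\mathrm{tr}\big(u(e(h)-e(k))\big)-\sum_{\alpha,a,b}|(\phi_\alpha)_{ba}|^2(1-e^{s_b-s_a})(u_a-u_b).$$
The first term is integrable, because $u$ is self-adjoint for both metrics and has eigenvalues in $(-1,1)$. The sum is at least $\frac14|[\phi,u]|^2$ by (4.1). Since $\mathrm{tr}(m\log\cosh s)\ge0$, both claims follow. ∎

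### 4.2 Asymptotic solution

Let $\nu_n=\frac d{dt}\log^{(n)}t$, with $\nu_0=1$. These functions are not integrable at infinity, and $\nu_n(t)=t^{-1}\nu_{n-1}(\log t)$. Write $f\in\mathcal S^a$ if $(t\partial_t)^jf=O(t^{-a})$ for all $j\ge0$.

**Proposition 4.2.** *Let $E$ be a semistable representation with an iterated weight filtration of depth $n$. There are a metric on $E$, an orthogonal splitting $E=\bigoplus E_\lambda$ of the filtration, and a unital $*$-subalgebra $\mathcal B_\infty\subset\mathcal B$ with the following properties. The block diagonal part $\phi_0$ of $\phi$ satisfies $\mu(\phi_0)=\theta$, and $\mathcal B_\infty$ commutes with $\phi_0$ and with $D=\bigoplus L_\lambda^{1/2}$. For each invertible $c\in\mathcal B_\infty$ there is a path $g=g_c$, defined for $t\gg0$, such that:*

1. *$g=(1+o(1))cD$, $\ \phi^g\to\phi_0$, and $\dot gg^{-1}\in\mathcal S^1$.*
2. *$g^*g$ is an almost solution.*
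3. *Suppose that $t_k\to\infty$, that $u_k\to u$ are Hermitian, and that $|[\phi^{g(t_k)},u_k]|^2=o(\nu_n(t_k))$. Then $u$ agrees at the massive vertices with a Hermitian element of $\mathcal B_\infty$.*

We isolate the part of the inductive step that will be used again for bundles. Let $E$ be an object of any category as in Section 3, with an iterated weight filtration of depth $n\ge1$. Fix Hermitian metrics on the spaces $\mathrm{Ext}^1(S,S')$, and use orthonormal bases as arrows.

Suppose that the proposition holds for $E'$. It gives metrics on the $V_{S,\lambda}$, an algebra $\mathcal B_\infty$, and paths $x_c$. Put
$$V_S=\bigoplus_\lambda V_{S,\lambda},\qquad\mathcal B_0=\prod_S\mathrm{End}(V_S),\qquad\mathcal H=\bigoplus_{S,S'}\mathrm{Ext}^1(S,S')\otimes\mathrm{Hom}(V_S,V_{S'}).$$
Let $r\in\mathcal B_0$ act by $\lambda$ on $V_{S,\lambda}$. An operator $b$ has *degree* $d$ if $[r,b]=d\,b$. The moment map $\mu':\mathcal H\to\mathcal B_0$ is characterized by
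$$\sum_S\mathrm{tr}(\xi_S\,\mu'(\psi)_S)=\langle[\psi,\xi],\psi\rangle\qquad(\xi=\xi^*\in\mathcal B_0).\tag{4.2}$$

**Lemma 4.3.** *Put $y(t)=t^{r/2}x_c(\log t)$ and $\psi=y\epsilon y^{-1}$.*

1. *We have $y=(1+o(1))cD$, $\ \dot yy^{-1}\in\mathcal S^1$ and $\psi\in\mathcal S^{1/2}$. Conjugation by $y$ preserves degrees, and in degree $-d$ it has norm $O(t^{-d/2}(\log t)^C)$.*
2. *For each $S$, the function $m(S)w(y)_S-\mu'(\psi)_S$ is integrable.*
3. *Suppose that $t_k\to\infty$, that $\xi_k\to\xi$ are Hermitian elements of $\mathcal B_0$, and that $|[\psi(t_k),\xi_k]|^2=o(\nu_n(t_k))$. Then $\xi$ agrees at all massive $S$ with a Hermitian element of $\mathcal B_\infty$.*

*Proof.* The path $x=x_c$ commutes with $r$. Evaluating it and its derivative at $\log t$, we get
$$t\dot yy^{-1}=r/2+\dot xx^{-1},\qquad\psi=t^{-1/2}\epsilon^x,\qquad\dot\psi=[\dot yy^{-1},\psi].$$
This gives (1). The expression in (2) is $t^{-1}(m'w(x)-\mu'(\epsilon^x)+\theta')$, which is integrable by change of variables.

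In (3) we have $|[\epsilon^{x(\log t_k)},\xi_k]|^2=o(\nu_{n-1}(\log t_k))$. Take components of degree $-1$ and apply Proposition 4.2(3) to $E'$. This proves the claim for the degree zero part of $\xi$.

In the limit, $\xi$ commutes with $\epsilon_0=\lim\epsilon^x$. Being Hermitian, it also commutes with $\mu'(\epsilon_0)=\theta'$, which equals $m(S)r$ on $V_S$. So $\xi_S$ has degree zero whenever $m(S)>0$. ∎

*Proof of Proposition 4.2.* Give each stable factor $S$ a harmonic metric. If $n=0$, take an orthogonal decomposition $E=\bigoplus S\otimes V_S$, and put $\mathcal B_\infty=\prod\mathrm{End}(V_S)$ and $g_c=c$.

Let $n\ge1$. Splitting the first weight filtration identifies the vector spaces of $E$ with $\bigoplus S\otimes V_S$. We get $\phi=\phi_0+\sum_{d>0}\phi_{-d}$, with $\mu(\phi_0)=\theta$. Since $\mathrm{Ext}^1$ is the cokernel of $[\phi_0,\cdot]$, we identify $\mathcal H$ with $\ker[\phi_0^*,\cdot]$. This defines the metrics on the Ext spaces. Induction supplies the metrics on the $V_S$, their finer splitting, and $\mathcal B_\infty$.

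For increasing $d$, conjugate $\phi$ by $1+b$, with $b$ of degree $-d$, to arrange that $\phi_{-d}\in\mathcal H$. We claim that then
$$\phi_{-d}=0\quad(0<d<1),\qquad\phi_{-1}=\epsilon.\tag{4.3}$$
Suppose that the components of degree strictly between $-d$ and $0$ vanish. Then $E_{\le\lambda}/E_{<\lambda-d}$ is the direct sum of the intermediate graded pieces and the extension of $\mathrm{gr}_\lambda$ by $\mathrm{gr}_{\lambda-d}$ with class $\phi_{-d}$. For $d<1$ this extension splits. For $d=1$ its class is $\epsilon_\lambda$. This proves (4.3).

Thus $\phi^y=\phi_0+\psi+\varphi$, where $\varphi\in\mathcal H$ is $O(t^{-1/2-\delta})$ for some $0<\delta<\frac12$.

The operator $\Delta=[\phi_0^*,[\phi_0,\cdot]]$ on $\mathcal B$ has kernel $\mathcal B_0$. It commutes with $*$ because $\mu(\phi_0)$ is central. Let $P$ be the orthogonal projection onto $\mathcal B_0$, and $G$ the Green's operator, so that $\Delta G=1-P$. Define
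$$v=G(\mu(\psi)-m\,w(y))\in\mathcal S^1,\qquad g=e^{v/2}y.$$
Then $\dot gg^{-1}-\dot yy^{-1}\in\mathcal S^2$, and
$$\phi^g=\phi_0+\psi+\varphi+\tfrac12[v,\phi_0]+O(t^{-3/2}).$$
This proves (1).

Since $[\phi_0^*,\psi+\varphi]=0$, we have $\mu(\phi^g)=\theta+\mu(\psi)-\Delta v+O(t^{-1-\delta})$. Hence
$$m\,w(g)-\mu(\phi^g)+\theta=P(m\,w(y)-\mu(\psi))+O(t^{-1-\delta}).$$
By (4.2), the $S$-component of the first term is $(m(S)w(y)_S-\mu'(\psi)_S)/\dim S$. So (2) follows from Lemma 4.3(2).

Under the hypothesis of (3) we have $[\phi_0,u_k]=O(t_k^{-1/2})$, so $u_k=Pu_k+O(t_k^{-1/2})$. Therefore
$$[\phi^g,u_k]=[\phi_0,u_k]+[\psi,Pu_k]+O(t_k^{-1/2-\delta}).$$
The second term lies in $\mathcal H$, so it is orthogonal to the first. Thus Lemma 4.3(3) applies to $Pu_k$. A massless $S$ is zero at every massive vertex, and (3) follows. ∎

### 4.3 Convergence

The last step follows the pattern of Opial's argument for nonexpansive maps [O].

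*Proof of Theorem A.* Existence is Proposition 4.2(2). Given an almost solution $h$, put
$$e^{s_c}=(g_c^*)^{-1}hg_c^{-1},\qquad d_c=\mathrm{tr}(m\log\cosh s_c).$$
By Lemma 4.1 each $d_c$ converges. In particular $s_1$ is bounded at the massive vertices.

The function $|[\phi^{g_1},\tanh s_1]|^2$ is integrable and $\nu_n$ is not. So the former is $o(\nu_n)$ along some sequence $t_k\to\infty$. Along a subsequence, Proposition 4.2(3) shows that $\tanh s_1$ converges at the massive vertices to a Hermitian $\xi\in\mathcal B_\infty$. The eigenvalues of $\xi$ at those vertices lie in $(-1,1)$.

Let $c=f(\xi)\in\mathcal B_\infty$, where $f=\exp(\frac12\mathrm{artanh})$ on $(-1,1)$ and $f=1$ elsewhere. Then $D^{-1}hD^{-1}\to c^2$ along $t_k$ at the massive vertices, so $d_c(t_k)\to0$.

Since $d_c$ converges, its limit is zero. Thus $D^{-1}hD^{-1}\to c^2$ at the massive vertices as $t\to\infty$. The metric $h_\infty=c^2$ is harmonic for $\phi_0$. Finally $L_\lambda^{-1/2}Dv\to[v]$ for $v\in E_{\le\lambda}$, which gives (1.3). ∎

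## 5. Instantons

In this section $\mathbb C^2$ carries the form $i\sum dz_j\wedge d\bar z_j$, and integrals are taken with respect to Lebesgue measure. Constants depend only on the dimensions of the Hermitian spaces $V$ and $W$.

### 5.1 Monads

We recall the construction of [ADHM, D1]. Let $\gamma=(B_1,B_2,I,J)$, where $B_j\in\mathrm{End}V$, $I:W\to V$, $J:V\to W$, and $[B_1,B_2]+IJ=0$. As a quiver representation it has
$$\mu(\gamma)_V=\sum[B_j^*,B_j]+J^*J-II^*,\qquad\mu(\gamma)_W=I^*I-JJ^*.$$
With $b_j=B_j-z_j$, its *monad* is the complex of trivial bundles, in degrees $-1,0,1$,
$$V\xrightarrow{\ \alpha=(b_1,b_2,J)^T\ }V\oplus V\oplus W\xrightarrow{\ \beta=(-b_2,b_1,I)\ }V.$$
Assume that $\alpha$ is injective and $\beta$ is surjective everywhere. Put $N_1=\alpha^*\alpha$ and $N_2=\beta\beta^*$, so that $N_1-N_2=\mu(\gamma)_V$. The cohomology bundle $\mathcal E_\gamma$ is the image of
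$$\Pi=1-\alpha N_1^{-1}\alpha^*-\beta^*N_2^{-1}\beta,$$
and its Chern connection is $\Pi\circ d$.

Let $\pi_1,\pi_2,\pi_W$ be the projections from the middle term, and let $\tau_j=\partial_j\beta$, so $\tau_1=-\pi_2$ and $\tau_2=\pi_1$. Then
$$\Pi\,\partial_j\Pi=\Pi\pi_j^*N_1^{-1}\alpha^*,\qquad(\partial_j\Pi)\Pi=-\beta^*N_2^{-1}\tau_j\Pi,\tag{5.1}$$
$$F_{j\bar k}=\Pi(\pi_j^*N_1^{-1}\pi_k-\tau_k^*N_2^{-1}\tau_j)\Pi,\qquad K=\sum_j\Pi\pi_j^*(N_1^{-1}-N_2^{-1})\pi_j\Pi.\tag{5.2}$$

Where $A=|z|^2-\bar z_1B_1-\bar z_2B_2$ is invertible, define
$$\iota=(-\bar z_2A^{-1}I,\ \bar z_1A^{-1}I,\ 1)^T,\qquad\varpi=(\bar z_1JA^{-1},\ \bar z_2JA^{-1},\ 1).$$
We have $\beta\iota=0$, $\varpi\alpha=0$ and $\varpi\iota=1$. So $\iota$ identifies $\mathcal E_\gamma$ smoothly with $W$, compatibly with conjugation of $\gamma$. The Dolbeault operator becomes $\bar\partial+\varpi\bar\partial\iota$, where
$$\varpi\bar\partial\iota=JA^{-2}I\,(\bar z_2d\bar z_1-\bar z_1d\bar z_2).\tag{5.3}$$
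For $|\gamma|\ll|z|$ we have $\alpha^*\iota=J^*+O(|\gamma|^2/|z|)$. So the metric is
$$\iota^*\Pi\iota=1+\mu(\gamma)_W|z|^{-2}+O(|\gamma|^3|z|^{-3}).\tag{5.4}$$
By analyticity and invariance under scaling of $(\gamma,z)$, the error bound persists under the derivatives $|z|^j\nabla^j$.

### 5.2 Uniform estimates

The next proposition makes no assumption on how close $\gamma$ is to degenerate data. Its proof perturbs the classical normalization identity for Dirac zero modes (see [CG]). Part (3) is related to the isometry theorem of [M].

**Proposition 5.1.** *Let $\zeta>0$ and $|\mu(\gamma)_V|\le\zeta$. Suppose that $(|\gamma|+\sqrt\zeta)/R$ is sufficiently small.*

1. *The integral of $|F|$ over any ball of radius $\rho$ is at most $C\rho^2$.*
2. *$\int_{|z|\le R}|K|\le C\zeta$.*
3. *Let $u$ be a smooth Hermitian endomorphism of $\mathcal E_\gamma$ over $|z|\le2R$, with eigenvalues in $[-1,1]$. Let $\xi_W\in\mathrm{End}W$ be Hermitian, and let $M$ be the mean of $|\pi_Wu\pi_W^*-\xi_W|$ over $R\le|z|\le2R$. Then there is a Hermitian $\xi_V\in\mathrm{End}V$ with $|\xi_V|\le C$ such that $\xi=(\xi_V,\xi_W)$ satisfies*
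$$|[\gamma,\xi]|\le C\big(\|\bar\partial u\|_{L^2}+\sqrt\zeta+|\gamma|^2/R+|\gamma|M\big).$$

*Proof.* (1) We have
$$\partial_j\bar\partial_j\log\det N_1=|(1-\alpha N_1^{-1}\alpha^*)\pi_j^*N_1^{-1/2}|^2\ge|\Pi\pi_j^*N_1^{-1/2}|^2,$$
and similarly for $N_2$, with $\tau_j$ in place of $\pi_j$. By (5.2), $|F|$ is bounded by a multiple of the Laplacian of the plurisubharmonic function $\log(\det N_1\det N_2)$.

By Lelong's monotonicity, the integral of this Laplacian over a ball, divided by $\rho^2$, is nondecreasing in the radius $\rho$. The function is $4\dim V\log|z|+O(1)$ at infinity, so the limit is a fixed multiple of $\dim V$.

(2) Put $N=\frac12(N_1+N_2)$, $f=N^{-1}$ and $\Psi_j=f\pi_j\Pi$. Let $X_1,\dots,X_4$ be the Hermitian real and imaginary parts of $B_1,B_2$, and $x_1,\dots,x_4$ the corresponding real coordinates. Then
$$N\ge\sum(X_a-x_a)^2\ge d^2,$$
where $d$ is the distance to the set $\prod_a\mathrm{Spec}X_a$. This set has at most $(\dim V)^4$ points.

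Choose a cutoff $\chi_0$ which vanishes for $d\le\sqrt\zeta$, equals one for $d\ge2\sqrt\zeta$, and satisfies $|\nabla^j\chi_0|\le C\zeta^{-j/2}$ for $j\le2$. Let $\chi_1(|z|^2)$ be a rescaled radial cutoff, equal to one for $|z|\le R$ and supported in $|z|<2R$. Put $\chi=\chi_0\chi_1$.

On the support of $\chi$ we have $\frac12N\le N_i\le\frac32N$. The operators $b_jf^{1/2}$ and $b_j^*f^{1/2}$ are bounded, and $\partial_jf=fb_j^*f$. Consequently
$$\begin{aligned}\sum\Psi_j\Psi_j^*&=f\Big(2-\sum b_jN_1^{-1}b_j^*-\sum b_j^*N_2^{-1}b_j\Big)f\\&=-\sum\partial_j\bar\partial_jf+O(\zeta d^{-6}),\end{aligned}$$
where the error comes from replacing $N_i^{-1}$ by $f$. Integration by parts gives
$$\int\chi\sum|\Psi_j|^2\le C\int|\nabla^2\chi|\,d^{-2}+C\zeta\int_{d\ge\sqrt\zeta}d^{-6}\le C.\tag{5.5}$$
By (5.2),
$$K=-\sum\Psi_j^*(NN_1^{-1})\,\mu(\gamma)_V\,(N_2^{-1}N)\Psi_j.$$
The factors in parentheses have operator norm at most $2$ where $d\ge\sqrt\zeta$. So (2) follows from (5.5) on $d\ge2\sqrt\zeta$, and from (1) on the remaining balls.

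(3) Let $\eta$ be any quadruple of the same shape as $\gamma$, with $|\eta|=1$. Let $\alpha_\eta,\beta_\eta$ be the constant matrices formed from $\eta$ as $\alpha(0),\beta(0)$ are formed from $\gamma$. Put
$$T_j=\Pi(\alpha_\eta f\pi_j+\tau_j^*f\beta_\eta)\Pi.$$
Then $|T_j|\le Cd^{-2}$, and $\int\chi|T_j|^2\le C$ by (5.5).

Differentiate using (5.1) and replace $N_i^{-1}$ by $f$, at a cost of $O(\zeta d^{-5})$. Four of the six resulting terms cancel, because
$$\sum\pi_j\beta^*f\tau_j=\sum b_j^*f\pi_j,\qquad\sum\pi_j^*f\alpha^*\tau_j^*=-\sum\tau_j^*fb_j^*.$$
Since $\alpha^*\alpha_\eta-\beta_\eta\beta^*=[\gamma^*,\eta]_V$, the other two give
$$\sum\nabla_jT_j=\sum\Psi_j^*[\gamma^*,\eta]_V\Psi_j+O(\zeta d^{-5}).\tag{5.6}$$

On $R\le|z|\le2R$ we have $\Pi=\pi_W^*\pi_W+O(|\gamma|/R)$ and $|z|^2f=1+O(|\gamma|/R)$. The identities $\alpha^*\Pi=0$ and $\Pi\beta^*=0$ give
$$\sum\bar z_j\pi_j\Pi=J^*\pi_W+O(|\gamma|^2/R),\qquad\sum\bar z_j\Pi\tau_j^*=-\pi_W^*I^*+O(|\gamma|^2/R).$$
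Hence, on this annulus,
$$\sum\bar z_jT_j=-|z|^{-2}\pi_W^*[\gamma^*,\eta]_W\pi_W+O(|\gamma|^2R^{-3}).\tag{5.7}$$

Define $\xi_V=\pi^{-2}\int\chi\sum\Psi_ju\Psi_j^*$. It is bounded by (5.5) and independent of $\eta$. Now expand $\int\sum\partial_j(\chi\,\mathrm{tr}(uT_j))=0$.

- The derivative of $u$ contributes $O(\|\bar\partial u\|_{L^2})$, since $u$ is Hermitian.
- The derivative of $T_j$ contributes $\pi^2\mathrm{tr}(\xi_V[\gamma^*,\eta]_V)+O(\sqrt\zeta)$, by (5.6).
- The derivative of $\chi_0$ contributes $O(\sqrt\zeta)$.
- The derivative of $\chi_1$ contributes $\pi^2\mathrm{tr}(\xi_W[\gamma^*,\eta]_W)+O(|\gamma|^2/R+|\gamma|M)$, by (5.7) and $\int\chi_1'(|z|^2)|z|^{-2}=-\pi^2$.

Finally $\mathrm{tr}(\xi[\gamma^*,\eta])=\langle[\gamma,\xi],\eta\rangle$, and $\eta$ was arbitrary. ∎

## 6. Gradient flow on vector bundles

We prove Theorem B for surfaces. In the locally free case in other dimensions, the proof is the same with every step involving $Z$ omitted. Adding a trivial level if necessary, we assume $n\ge1$.

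### 6.1 Normal form

For now we filter $E$ by the first two labels $\ell=(\lambda_0,\lambda_1)$ only, and write $\ell-d=(\lambda_0,\lambda_1-d)$. Put $W=\bigoplus W_\ell$ and $V_p=\bigoplus V_{p,\ell}$, and let $r_0$ act by $\lambda_0$. A block from $\ell$ to $\ell-d$ has degree $-d$. A block which lowers $\lambda_0$ is assigned degree $-\infty$.

Give each stable bundle $S$ a Hermitian–Einstein metric. Near each $p\in Z$ choose a coordinate ball $U$ with $\omega=i\sum dz_j\wedge d\bar z_j$ at $p$, and holomorphic frames of the $S$ which are unitary at $p$. The volume form at $p$ is then four times Lebesgue measure. Let $\rho$ be a function which equals $|z|$ near $Z$ and is smooth and positive on $X^\circ$.

**Lemma 6.1.** *The filtered object $E|_U$ is isomorphic to the monad of data $\gamma$ on $(V_p,W_p)$, by an isomorphism inducing the identity on graded pieces. All components of $\gamma$ have degree at most $-1$. Under the identifications*
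$$\mathrm{Ext}^1(S,\mathcal O_p[-1])=S_p^*,\quad\mathrm{Ext}^1(\mathcal O_p[-1],S)=S_p,\quad\mathrm{Ext}^1(\mathcal O_p,\mathcal O_p)=\mathbb C^2,\tag{6.1}$$
*the component $\gamma_{-1}$ is the part of $\epsilon$ involving $p$.*

*Proof.* The monad with $V=\mathbb C$, $W=0$ and $B_j=0$ is the Koszul complex $\mathcal K\simeq\mathcal O_p[-1]$. Let $\mathcal C$ be the monad of any strictly triangular data, possibly degenerate. We describe its extensions on $U$.

First, $\mathrm{Hom}(\mathcal O,\mathcal C[1])$ is the cokernel of $\beta$ on sections. Write a section of $V\otimes\mathcal O$ as $f(0)+z_1f_1+z_2f_2$. Modulo the image of $\beta$ we have $z_jf_j\equiv B_jf_j$. By triangularity, iterating this leaves a constant vector. So every extension of $\mathcal O$ by $\mathcal C$ is obtained by adding a column to $I$.

Second, $\mathcal K^\vee\otimes\mathcal C\simeq\mathcal C|_{z=0}[-1]$. So $\mathrm{Hom}(\mathcal K,\mathcal C[1])=\ker\beta(0)/\mathrm{im}\,\alpha(0)$, by evaluating the component $\mathcal K^{-1}\to\mathcal C^0$ at zero. A representative $(c_1,c_2,c_3)$ supplies new columns of $B_1,B_2,J$ which realize the extension. The condition $\beta(0)(c_1,c_2,c_3)^T=0$ is exactly the new column of the equation $[B_1,B_2]+IJ=0$.

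These descriptions are natural in the data, and they define (6.1). Now induct on $\ell$. As in (3.1), the class of $E_{\le\ell}$ lifts to $\mathrm{Ext}^1(\mathrm{gr}_\ell,E_{\le\ell-1})$. Represent its restriction to $U$ by columns in the monad of $E_{\le\ell-1}$, and adjoin these columns to the monad of $E_{<\ell}$. The connecting morphisms agree, so the isomorphism extends to $E_{\le\ell}$. Projection to $\mathrm{gr}_{\ell-1}$ identifies $\gamma_{-1}$. ∎

Since $E$ is locally free, $\alpha(0)$ is injective and $\beta(0)$ is surjective. Since the $B_j$ are strictly triangular, the same holds at every $z\ne0$, and $A$ is invertible there. Thus Section 5 applies, and $\iota$ splits the filtration on $U\setminus\{p\}$.

**Lemma 6.2.** *There is a smooth splitting $E\cong W$ over $X^\circ$, in which $\bar\partial_E=\bar\partial+a$, with the following properties.*

1. *$a_{-d}=0$ for $d<1$. For $1\le d<2$, the form $a_{-d}$ is smooth on $X$ and $\bar\partial^*a_{-d}=0$. The form $a_{-1}$ is harmonic and represents the part of $\epsilon$ between bundles.*
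2. *Near $p$, the form $a_{-2}-J_{-1}I_{-1}\kappa$ is smooth, where $\kappa=|z|^{-4}(\bar z_2d\bar z_1-\bar z_1d\bar z_2)$. For $2\le d<\infty$ we have $\nabla^ja_{-d}=O(\rho^{-1-d-j})$. The form $a_{-\infty}$ and its derivatives grow polynomially in $1/\rho$.*
3. *Near $p$, the splitting differs from $\iota$ by a factor $1+b$, where $b$ has negative degree and is smooth across $p$.*

*Proof.* Extend the splittings $\iota$ over $X^\circ$ by a partition of unity. By (5.3), the components of degree greater than $-2$ vanish near $Z$. Expanding $A^{-2}$ gives (2): a term with $k$ factors $B_j$ has size $|z|^{-3-k}$ and degree at most $-k-2$.

For increasing $d<2$, write $a_{-d}=\bar\partial b+(\text{a coclosed form})$ on $X$, and apply the gauge transformation $1+b$. This makes $a_{-d}$ coclosed, leaves the earlier components unchanged, and preserves (2) and (3).

Suppose that the components of degree greater than $-d$ vanish, with $d\le1$. Integrability gives $\bar\partial a_{-d}=0$, so $a_{-d}$ is harmonic. The argument for (4.3) shows that its class on $X^\circ$ is zero if $d<1$, and is the restriction of $\epsilon$ if $d=1$. By Hartogs' theorem, restriction to $X^\circ$ is injective on $H^1$ of a vector bundle. This proves (1). ∎

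Give the Ext groups between bundles the $L^2$ metric on harmonic forms. Give the groups (6.1) $4\pi^2$ times their standard metrics. With these choices, Lemma 4.3 provides metrics on the multiplicity spaces, an algebra $\mathcal B_\infty$, and a path $y$ for each invertible $c\in\mathcal B_\infty$.

### 6.2 Asymptotic solution

**Proposition 6.3.** *For each invertible $c\in\mathcal B_\infty$ there is a smooth path $k_c$ of smooth metrics on $E$ with $\int^\infty\|e(k_c)\|_{L^1}\,dt<\infty$. Locally uniformly on $X^\circ$ we have $e(k_c)\to0$ and $D^{-1}k_cD^{-1}\to c^*c$, where $D=\bigoplus L_\lambda^{1/2}$. The error $e(k_c)$ is measured in the metric $k_c$.*

*Proof.* Consider the finite set formed by $0,1,2$ and all differences of labels $\lambda_1$. Choose $\delta>0$ so that its elements are more than $10\delta$ apart. Put
$$R=t^{-1/2+\delta},\qquad Y=e^{r_0t/2}y.$$
A hat denotes conjugation by $Y$, and $\lesssim$ denotes a bound up to a factor $C(\log t)^C$. Blocks of degree $-d$ acquire a factor $\lesssim t^{-d/2}$, and blocks of degree $-\infty$ an exponentially small one.

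We have $\psi=(\hat a_{-1},\hat\gamma_{-1})=O(t^{-1/2})$. Since points are massless, Lemma 4.3(2) shows that $\mu(\hat\gamma_{-1})_V$ is integrable. Hence
$$\zeta=t^{-2}+\sum_p|\mu(\hat\gamma)_V|$$
is integrable. It is also $O(t^{-1})$.

*The outer metric.* On the subbundle of $\mathrm{End}W$ commuting with $r_0$, the Kähler identities give $\Delta:=\bar\partial^*\bar\partial=\frac12\nabla^*\nabla$. Let $P$ be the projection onto parallel sections, and $G$ the Green's operator. Write $[a^*,a]=\sum[a_j^*,a_j]$ in a unitary coframe. Define the distribution
$$\varrho=[\hat a_{-1}^*,\hat a_{-1}]+\bar\partial^*\hat a_{-2}+(\bar\partial^*\hat a_{-2})^*+4\pi^2\sum_p\mu(\hat\gamma_{-1})_W\,\delta_p,$$
and put
$$v=G\varrho,\qquad g=e^{v/2}Y,\qquad k_{\rm out}=g^*g.$$

The coefficients of $\kappa$ are $-\partial_2|z|^{-2}$ and $\partial_1|z|^{-2}$, so its flat divergence vanishes as a distribution. The metrics differ from constant ones by $O(|z|)$. Hence the distributions $\bar\partial^*a_{-2}$ and $\Delta(\xi|z|^{-2})-4\pi^2\xi\delta_p$, for constant $\xi$, are functions near $p$, with $j$-th derivatives $O(\rho^{-3-j})$.

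The kernel of $G$ is $O(\mathrm{dist}^{-2})$. Together with interior estimates, this shows that $G$ sends such functions to functions with $j$-th derivatives $O(\rho^{-1-j})$.

Now $\varrho$ stays in a fixed finite-dimensional space. Its coefficients are $\lesssim t^{-1}$, and their time derivatives are $\lesssim t^{-2}$. Thus
$$\nabla^jv\lesssim t^{-1}\rho^{-2-j},\qquad\dot v\lesssim t^{-2}\rho^{-2},\tag{6.2}$$
and near $p$
$$\nabla^j\big(v-\mu(\hat\gamma_{-1})_W|z|^{-2}\big)\lesssim t^{-1}\rho^{-1-j}.\tag{6.3}$$

We work on $\rho\ge R$, where $v\lesssim t^{-2\delta}$. Gauge transformation by $g$ replaces $a$ by
$$a^g=\hat a-\tfrac12\bar\partial v+b,\qquad|b|+\rho|\nabla b|\lesssim t^{-1}\rho^{-2}(t^{-1/2}+t^{-1}\rho^{-3}).$$
By Lemma 6.2 and (6.2), on this region
$$\|a^g-\hat a_{-1}\|_{L^2}\lesssim t^{-1/2-\delta},\tag{6.4}$$
$$\|\nabla b\|_{L^1}\lesssim t^{-1-2\delta},\qquad\|\nabla\hat a_{-d}\|_{L^1}\lesssim t^{-1-(d-2)\delta}\quad(2<d<\infty).$$
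Moreover $w(g)-r_0-w(y)\lesssim t^{-2}\rho^{-2}$. Substitute these bounds into
$$g\,e(k_{\rm out})\,g^{-1}=w(g)-r_0-\bar\partial^*a^g-(\bar\partial^*a^g)^*-[(a^g)^*,a^g].$$
Since $\bar\partial^*\hat a_{-d}=0$ for $d<2$ and $\Delta v=\varrho-P\varrho$, the result is $w(y)-P\varrho$, up to a term of $L^1$ norm $O(t^{-1-\delta'})$ with $\delta'>0$.

The projection $P$ kills the two divergence terms in $\varrho$. So (4.2) gives $m(S)(P\varrho)_S=\mu'(\psi)_S$ for each stable bundle $S$. By Lemma 4.3(2), $w(y)-P\varrho$ is integrable in time. Therefore so is $\|e(k_{\rm out})\|_{L^1(\rho\ge R)}$. The same pointwise bounds prove both assertions on compact subsets of $X^\circ$.

*The inner metric.* Give the middle term of the monad at $p$ the metric $Y^*Y$, and let $k_{\rm in}$ be the induced metric on $E|_U$. Then $Y$ is an isometry onto $\mathcal E_{\hat\gamma}$.

On $|z|\le2R$, the form $\omega$ differs from the flat one by $O(R)$. So Proposition 5.1(1) and (2) give
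$$\int_{|z|\le2R}|K_{k_{\rm in}}|\le C(\zeta+R^3),$$
which is integrable in time. Also $w(Y)$ is bounded, so $-Ck_{\rm in}\le\dot k_{\rm in}\le Ck_{\rm in}$, because such inequalities pass to subquotients.

*Gluing.* On $R\le|z|\le3R$ write each metric as $Y^*HY$, and measure $H$ in the norm $\sum_{j\le2}R^j\sup|\nabla^jH|$. We claim that
$$H-1-\mu(\hat\gamma_{-1})_W|z|^{-2}\lesssim t^{-3\delta}\tag{6.5}$$
for both metrics. For $k_{\rm out}$ this follows from (6.2) and (6.3). For $k_{\rm in}$ it follows from (5.4), after three corrections:

- replacing $\hat\gamma$ by $\hat\gamma_{-1}$ costs $\lesssim t^{-7\delta}$;
- the change of splitting in Lemma 6.2(3) costs $\lesssim t^{-5\delta}$;
- the variation of the metric on $W$ costs $O(R)$.

Put $k_c=\chi k_{\rm in}+(1-\chi)k_{\rm out}$, where $\chi=\chi(|z|/R)$ equals one for $|z|\le2R$ and vanishes for $|z|\ge3R$.

Both $R\hat a$ and $R^2\nabla\hat a$ are bounded on the gluing annulus. So by (6.5), the mean curvature of $k_c$ there differs from that of $k_{\rm out}$ by $\lesssim t^{-3\delta}R^{-2}$. The integral of this difference is $\lesssim t^{-3\delta}R^2=t^{-1-\delta}$.

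Finally, $k_c^{-1}\dot k_c$ is bounded on $|z|\le3R$, and $k_{\rm out}^{-1}\dot k_{\rm out}$ is bounded on the annulus. These terms contribute $O(R^4)$, which is integrable. ∎

### 6.3 Convergence

The following is a variant of the standard comparison computations in [D2, UY].

**Lemma 6.4.** *Let $h=ke^s$ solve (1.2). Put $u=\tanh s$ and $q=\mathrm{tr}\log\cosh s$. Then*
$$(\partial_t+\Delta)q+\tfrac14|\bar\partial_Eu|_k^2\le C|e(k)|_k.$$

*Proof.* We have $\dot q=\mathrm{tr}(u(h^{-1}\dot h-k^{-1}\dot k))$ and $K_h-K_k=-\sum\nabla_{\bar j}(e^{-s}\nabla_je^s)$. Also $\mathrm{tr}(ue^{-s}\nabla_je^s)=\partial_jq$. In an eigenbasis of $s$ it follows that
$$\mathrm{tr}(u(K_h-K_k))=\Delta q+\sum_{j,a,b}\frac{(1-e^{s_b-s_a})(u_a-u_b)}{(s_a-s_b)^2}\,|(\nabla_js)_{ab}|^2,$$
where the quotient is extended by continuity. Now apply (4.1). ∎

*Proof of Theorem B.* Let $q_c$ be the function $q$ for $k=k_c$. Integrating Lemma 6.4 shows that $\int_Xq_c$ converges for every $c$.

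Take $c=1$. The same lemma shows that
$$\mathcal D=\|\bar\partial_Eu\|_{L^2}^2+\zeta+t^{-1-\delta}$$
is integrable. Choose a sequence of times tending to infinity along which $\mathcal D=o(\nu_n)$. In particular $\|\bar\partial_Eu\|_{L^2}=O(t^{-1/2})$ along it. At these times we will construct bounded Hermitian elements $\xi\in\mathcal B_0$ with
$$|[\psi,\xi]|^2=O(\mathcal D).\tag{6.6}$$

*The bundle components.* On $\rho\ge R$ write $k_1=Y^*HY$, and now put $g=H^{1/2}Y$. This changes $g$ only on the annuli. There $H-1\lesssim t^{-2\delta}$ in the scaled norm, so (6.4) remains true.

Use $g$ to regard $u$ as a Hermitian section of $\mathrm{End}W$ over $\rho\ge R$. Then $\bar\partial_Eu=\bar\partial u+[a^g,u]$, so $\|\nabla u\|_{L^2(\rho\ge R)}=O(t^{-1/2})$.

Extend this section into each ball $|z|<R$ as follows. In a unitary frame, reflect it in the boundary sphere and interpolate to its mean over $R\le|z|\le2R$. By the Poincaré inequality on the annulus, we get a bounded Hermitian section $\tilde u$ with $\|\nabla\tilde u\|_{L^2(X)}=O(t^{-1/2})$.

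Let $\xi_W$ be the projection of $\tilde u$ onto the parallel sections of $\mathrm{End}W$. These sections form the massive factors of $\mathcal B_0$. The Poincaré inequality on $X$ gives
$$\|\tilde u-\xi_W\|_{W^{1,2}}=O(t^{-1/2}).\tag{6.7}$$

Consider the form $\bar\partial\tilde u+[\hat a_{-1},\xi_W]$. On $\rho\ge R$ it equals
$$\bar\partial_Eu-[a^g-\hat a_{-1},u]-[\hat a_{-1},u-\xi_W],$$
which has $L^2$ norm $O(\mathcal D^{1/2})$ by (6.4) and (6.7). On $\rho<R$ it has $L^1$ norm $O(R^2t^{-1/2})$. Harmonic projection is bounded on $L^1$, kills $\bar\partial\tilde u$, and fixes $[\hat a_{-1},\xi_W]$. So $\|[\hat a_{-1},\xi_W]\|_{L^2}^2=O(\mathcal D)$.

*The point components.* On $|z|\le2R$, regard $u$ as an endomorphism of $\mathcal E_{\hat\gamma}$. On $R\le|z|\le2R$, our unitary identification $W\to\mathrm{im}\,\Pi$ is $\pi_W^*+O(t^{-\delta})$. This follows from the formula for $\iota$, Lemma 6.2(3), and (6.5).

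By (6.7) and the embedding $W^{1,2}\subset L^4$, the mean of $|\tilde u-\xi_W|$ over this annulus is $O(t^{-1/2}/R)=O(t^{-\delta})$. Thus Proposition 5.1(3) applies with $M=O(t^{-\delta})$. It gives a bounded $\xi_{V_p}$ with $|[\hat\gamma,\xi]|^2=O(\mathcal D)$.

The same bound holds with $\hat\gamma_{-1}$ in place of $\hat\gamma$. It survives when we discard the blocks of $\xi_{V_p}$ that do not commute with $r_0$. This proves (6.6).

*The limit.* Pass to a subsequence and apply Lemma 4.3(3). Then $\tilde u$ converges almost everywhere to the action on $W$ of a Hermitian element of $\mathcal B_\infty$. Since $\int q_1$ is bounded, Fatou's lemma shows that its eigenvalues on $W$ lie in $(-1,1)$.

Define $c$ from this element as in Section 4.3. Along our sequence $D^{-1}hD^{-1}\to c^2$ almost everywhere, so $q_c\to0$ almost everywhere.

Lemma 6.4 and the maximum principle give
$$q_c(t)\le e^{-\Delta}q_c(t-1)+C\int_0^1e^{-\sigma\Delta}|e(k_c)(t-\sigma)|\,d\sigma.\tag{6.8}$$
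The first term is uniformly bounded, and the second tends to zero in $L^1$. So the $q_c$ are uniformly integrable along our sequence, and $\int q_c\to0$ along it. As $\int q_c$ has a limit, it tends to zero as $t\to\infty$.

The first term in (6.8) now tends to zero uniformly. The second tends to zero uniformly on each compact subset of $X^\circ$. Indeed, $e(k_c)\to0$ uniformly on a neighborhood of that set. The contribution from outside the neighborhood is controlled by $\int_{t-1}^t\|e(k_c)\|_{L^1}$, since the heat kernel is bounded away from the diagonal.

Hence $D^{-1}hD^{-1}\to c^2$ locally uniformly on $X^\circ$. The endomorphism $c^2$ is positive, parallel, and preserves each $W_\lambda$. It therefore defines the required metric $h_\infty$, and (1.3) follows as in Section 4.3. ∎

## References

[ADHM] M. Atiyah, V. Drinfeld, N. Hitchin, Yu. Manin, *Construction of instantons*, Phys. Lett. A 65 (1978).

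[CG] E. Corrigan, P. Goddard, *Construction of instanton and monopole solutions and reciprocity*, Ann. Physics 154 (1984).

[DW1] G. Daskalopoulos, R. Wentworth, *Convergence properties of the Yang–Mills flow on Kähler surfaces*, J. Reine Angew. Math. 575 (2004).

[DW2] G. Daskalopoulos, R. Wentworth, *On the blow-up set of the Yang–Mills flow on Kähler surfaces*, Math. Z. 256 (2007).

[D1] S. Donaldson, *Instantons and geometric invariant theory*, Comm. Math. Phys. 93 (1984).

[D2] S. Donaldson, *Anti self-dual Yang–Mills connections over complex algebraic surfaces and stable vector bundles*, Proc. London Math. Soc. 50 (1985).

[HKKP1] F. Haiden, L. Katzarkov, M. Kontsevich, P. Pandit, *Semistability, modular lattices, and iterated logarithms*, arXiv:1706.01073.

[HKKP2] F. Haiden, L. Katzarkov, M. Kontsevich, P. Pandit, *Iterated logarithms and gradient flows*, arXiv:1802.04123.

[I] A. Ibáñez Núñez, *Refined Harder–Narasimhan filtrations in moduli theory*, arXiv:2311.18050.

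[K] A. King, *Moduli of representations of finite dimensional algebras*, Quart. J. Math. 45 (1994).

[L] S. T. Lam, *Semistability and asymptotics of geometric flows*, arXiv:2606.09235.

[LQ] J. Lo, Z. Qin, *Mini-walls for Bridgeland stability conditions on the derived category of sheaves over surfaces*, arXiv:1103.4352.

[M] A. Maciocia, *Metrics on the moduli spaces of instantons over Euclidean 4-space*, Comm. Math. Phys. 135 (1991).

[O] Z. Opial, *Weak convergence of the sequence of successive approximations for nonexpansive mappings*, Bull. Amer. Math. Soc. 73 (1967).

[R] C. M. Ringel, *Representations of K-species and bimodules*, J. Algebra 41 (1976).

[SWZ] Y. Sire, J. Wei, Y. Zheng, *Infinite time bubbling for the SU(2) Yang–Mills heat flow on $\mathbb R^4$*, arXiv:2208.13875.

[T] T. Tajakka, *Uhlenbeck compactification as a Bridgeland moduli space*, arXiv:2007.12237.

[UY] K. Uhlenbeck, S.-T. Yau, *On the existence of Hermitian–Yang–Mills connections in stable vector bundles*, Comm. Pure Appl. Math. 39 (1986).
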